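\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\EMD}{\mathbf{EMD}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\nm}[1]{\|#1\|_{\mathrm{E}}}
\newcommand{\hY}{\widehat{Y}}

\title{Streaming Euclidean EMD Below the Logarithmic Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of estimating the Earth Mover's Distance (EMD) between two $n$-point multisets $A,B\subset\R^d$ that are presented as a stream of insertions and deletions. In the plane, a constant factor is achievable in sublinear space [Andoni, Do Ba, Indyk, Woodruff, FOCS '09]. In high dimensions the best published ratio is $\tilde O(\log n)$, and it takes either two passes or an additive error [Chen, Jayaram, Levi, Waingarten, STOC '22].

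We show that a logarithmic ratio is not necessary. For every fixed $\eps>0$, we give a one-pass $O(\sqrt{\log n})$-approximation to Euclidean EMD in $n^{\eps}\cdot d\cdot\polylog(nd\Delta)$ bits, where $\Delta$ bounds the coordinates. The error is purely multiplicative. In $\ell_p$ with $1<p\le2$ the ratio is $O((\log n)^{1/p})$. The algorithm is a linear sketch, so it also runs in a constant number of rounds of massively parallel computation.

The proof adapts the ball-growth argument that Cohen-Addad, Chen, Jayaram, Levi and Waingarten developed for minimum spanning trees. We cut a smooth hierarchical decomposition at the few scales where the local discrepancy between $A$ and $B$ has grown by a factor $n^{\Omega(\eps)}$, and we show that each cut costs only $O(\sqrt{\log n})$ times the distance.
\end{abstract}

\tableofcontents

\section{Introduction}

The Earth Mover's Distance is the standard way to compare two distributions on a metric space. It is widely used in image retrieval and machine learning, where the points are often high-dimensional feature vectors~\cite{RTG00,CJLW22}. For multisets $A,B\subset\R^d$ of equal size it is the cost of a cheapest perfect matching,
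\[
\EMD_p(A,B)=\min_{\phi:A\to B\ \text{bijective}}\ \sum_{a\in A}\|a-\phi(a)\|_p .
\]
We write $\EMD=\EMD_2$. Offline, a $(1+\eps)$-approximation can be found in subquadratic time even in high dimensions; see~\cite{BCJW25} and its references.

Much less is known in sublinear space. In Indyk's model of geometric streams~\cite{Ind04}, points of $[\Delta]^d$ are inserted into and deleted from $A$ and $B$, and the algorithm must estimate the final distance. Randomly shifted quadtrees give an $O(d\log\Delta)$-approximation~\cite{Cha02,IT03,Ind04}. For high dimensions, Andoni, Indyk and Krauthgamer~\cite{AIK08} obtained $O(\log n\log(d\Delta))$. Chen, Jayaram, Levi and Waingarten~\cite{CJLW22} improved this to $\tilde O(\log n)$ in two passes, or in one pass with an additive error. All of these algorithms estimate EMD on a tree metric, and trees lose a logarithmic factor. General embeddings into $L_1$ lose one too, already over the planar grid~\cite{GO26,GORY26}.

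For several other problems, a small polynomial amount of space removes the logarithm. This holds for EMD in the plane~\cite{ADIW09}, and in high dimensions for facility location~\cite{CFJKVY} and the minimum spanning tree (MST)~\cite{CCJLW}. High-dimensional EMD is missing from this list (compare the recent account of such tradeoffs in~\cite{PSW26}). To our knowledge, no sketch of size $n^{1-\Omega(1)}$ was known to achieve a ratio of $o(\log n)$. This leaves the following question.

\begin{quote}
\begin{center}
\emph{Can high-dimensional Euclidean EMD be approximated within a factor $o(\log n)$ in one pass and truly sublinear space?}
\end{center}
\end{quote}

\subsection{Our Results}

We answer the question affirmatively, with a quadratic improvement of the ratio. Throughout, $n\ge2$ is a known upper bound on the final value of $|A|=|B|$.

\begin{theorem}\label{thm:main}
Fix $p\in(1,2]$. For every $\eps\in(0,1)$ there is a randomized linear sketch for multisets $A,B\subset[\Delta]^d$ that uses $n^{\eps}\cdot d\cdot\polylog(nd\Delta)$ bits, including its random seed, and with high probability returns a value $R$ such that
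\[
\EMD_p(A,B)\ \le\ R\ \le\ 2^{O(1/\eps)}\,(\log n)^{1/p}\cdot\EMD_p(A,B).
\]
The hidden constants depend only on $p$.
\end{theorem}

For constant $\eps$ the Euclidean ratio is $O(\sqrt{\log n})$. Taking $\eps=1/\sqrt{\log\log n}$ gives the ratio $(\log n)^{1/2+o(1)}$ in $n^{o(1)}d\cdot\polylog(nd\Delta)$ bits. Theorem~\ref{thm:main} follows by random projection from a result for moderate dimensions.

\begin{theorem}\label{thm:moderate}
For every $k\ge1$ and $\eps\in(0,1]$ there is a randomized linear sketch for multisets $A,B\subset[\Delta]^k$ that uses $(2^k n^\eps\log(n\Delta))^{O(1)}$ bits, and with probability at least $0.98$ returns a value $R$ such that
\[
\EMD(A,B)\ \le\ R\ \le\ O(\sqrt k/\eps)\cdot\EMD(A,B).
\]
\end{theorem}

The dimension and the precision enter this space bound as separate factors. By contrast, carrying the planar algorithm of~\cite{ADIW09} over to dimension $k$ takes $\Delta^{\Theta(\eps k)}$ space, which is superpolynomial when $k=\Theta(\log n)$ and $\Delta=n^{\Omega(1)}$.

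Linear sketches can be added up along a tree of machines. This gives the following consequence for the massively parallel computation (MPC) model.

\begin{corollary}\label{cor:mpc}
For every constant $\gamma\in(0,1)$, an $O(\sqrt{\log n})$-approximation to $\EMD(A,B)$ can be computed with high probability in $O(1/\gamma)$ MPC rounds, using $n^\gamma d\cdot\polylog(nd\Delta)$ memory per machine and near-linear total memory.
\end{corollary}

Constant-round algorithms based on tree embeddings have ratio $O(\log n)$ or more~\cite{GJKKQS26,BFOSS26}. Corollary~\ref{cor:mpc} improves the ratio, though it yields the cost and not a matching.

We do not know whether the exponent $1/2$ is optimal. In particular, we neither achieve nor rule out a constant factor in $n^\eps$ space, and our method gives no improvement for $p=1$.

\paragraph{Conceptual Contribution and Main Insights.}
Our starting point is the key idea of the streaming MST algorithm of~\cite{CCJLW}. That algorithm explores the ball around a sampled point as far as its memory allows, and accepts an error where the ball becomes too large to store. The volume of a ball grows with its radius, so it can jump by a factor $n^\eps$ only $O(1/\eps)$ times. One therefore pays per jump and not per scale. Three further insights make this work for EMD.
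\begin{enumerate}
\item The right notion of volume is the \emph{discrepancy} between $A$ and $B$, summed over the finer scales. Unlike the number of points, it can be recovered in one pass in the places where the cost lies.
\item Random cells should be replaced by overlapping \emph{smooth} cells. The error bound then holds deterministically, for all choices of the cutting scales at once. These scales can thus be chosen by looking at the very numbers we want to sketch.
\item The errors at the two ends of a block of scales add and do not multiply. Each is $O(\sqrt k)$ times the distance in dimension $k$.
\end{enumerate}

\paragraph{Other Related Work.}
Splitting EMD into a sum of small EMD instances is due to Indyk~\cite{Ind07}, and such sums were first sketched in~\cite{ADIW09}. There the scales are cut at fixed intervals. Charging distortion to the growth of balls is classical in metric embeddings~\cite{FRT04}. The factor $\sqrt k$ is familiar from random partitions of Euclidean space~\cite{CCGGP98}, and our structural lemma is in the spirit of Lipschitz extension by partitions of unity~\cite{LN05}. Our smooth cells form the B-spline pyramid of image processing~\cite{BA83}. Related smooth decompositions have been applied to EMD in low dimensions~\cite{SJ08,KNP19}. Our nested landmark sets resemble those of~\cite{TZ05}. We choose them by precision sampling~\cite{AKO11}, a tool also used in~\cite{CCJLW}, and we combine subsampling with heavy hitters as in~\cite{IW05}. On the negative side, it is known that EMD has no sketch of constant size and constant ratio~\cite{AIK08,AKR15}.

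\subsection{Techniques}

\subsubsection{Background: Estimating EMD Level by Level}
Let $\sigma=\ind_A-\ind_B$. A quadtree routes the surplus of each cell to the parent cell. The cost of any one level is comparable to at most the EMD, up to a factor that depends on the dimension. The trouble is that a short matched pair contributes to every coarser level, so the losses of all levels add up.

Suppose we merge consecutive levels into blocks, and solve the transportation problem inside each block optimally. Then we pay only at the boundaries between blocks. However, a block of $b$ levels in dimension $k$ has $2^{bk}$ cells below each top cell. After a random projection we have $k=\Theta(\log n)$, so blocks of a fixed height can contain only $O(1)$ levels.

\subsubsection{Paying Once per Jump in Volume}
Following~\cite{CCJLW}, we let the data determine the blocks. Give each cell a \emph{class} $j$ if the volume of its neighborhood is roughly between $\Gamma^j$ and $\Gamma^{j+1}$, for a budget $\Gamma=n^{O(\eps)}$. There are $O(1/\eps)$ classes, and the class never decreases on the way to the root. The cells of class $j$ below a single top cell form a \emph{piece}. A piece may span many levels, but it has only $\Gamma^{O(1)}$ cells.

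In one pass we cannot measure volume by counting points. All of the cost may lie in one small region, while many other regions hold numerous points that cancel. A small sketch cannot then describe the points in the relevant region. We therefore let $y_v$ be the surplus of cell $v$ times its side length, and measure the volume of a neighborhood by the $\ell_1$ norm of $y$ on it. A costly piece now has large volume, which is what allows us to recover it.

\subsubsection{Smooth Cells}
With a random quadtree this choice would be circular. The rare event that a short pair is cut creates discrepancy, which changes the classes, which in turn changes the price of the cut. We avoid this by using no random partition at all. Each point $x$ is spread over the $3^k$ nearest grid cells, with weights given by a product of quadratic B-splines. For grid spacing $h$, this moves mass by $O(h\sqrt k)$, while the distributions of $x$ and $x'$ differ by only $O(\|x-x'\|_2/h)$ in total variation. The product of the two bounds is the $O(\sqrt k)$ that we pay at a boundary.

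The distributions at successive levels are the marginals of a Markov chain, which plays the role of the path to the root. Neighborhoods overlap, so all walks that start near a given point enter a class at one of two consecutive levels. This is the only property of the classes that the structural lemma needs. The overlaps cost a factor $2^{O(k)}$ in space, which we can afford by projecting to $k=\Theta(\eps\log n)$ dimensions.

\subsubsection{A One-Pass Algorithm}
We divide each $y_u$ by a uniform random number and call $u$ a \emph{landmark} if the result exceeds a threshold. Classes are defined by the landmarks in a neighborhood, so they depend only on large coordinates of a linear function of the input. For each class, we subsample the possible top cells before the stream begins. One point-query sketch of the sampled neighborhoods then identifies their landmarks exactly, and recovers their pieces up to a negligible error.

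\subsection{Roadmap}
Section~\ref{sec:prelim} fixes notation and builds the smooth decomposition. Section~\ref{sec:estimator} defines the estimator and bounds its bias and variance. Section~\ref{sec:sketch} turns it into a linear sketch, which proves Theorem~\ref{thm:moderate}. Section~\ref{sec:high} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:mpc}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{The EMD Norm.}
Let $\delta_x$ be the unit mass at $x$. For a finitely supported signed measure $\mu$ on $\R^k$ of total mass zero, let $\nm\mu$ be the least Euclidean cost of transporting its positive part to its negative part. This is a norm, and $\nm{\ind_A-\ind_B}=\EMD(A,B)$. By Kantorovich duality, $\nm\mu$ is the maximum of $\langle\mu,f\rangle=\sum_x\mu(x)f(x)$ over all $1$-Lipschitz $f:\R^k\to\R$. Also $\langle\mu,f\rangle\le C\nm\mu$ whenever $f$ is $C$-Lipschitz on the support of $\mu$.

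\paragraph{Streams and Linear Sketches.}
A linear sketch stores integer linear forms in $\sigma=\ind_A-\ind_B$, with coefficients determined by a random seed. It can be maintained in one pass under insertions and deletions. Keeping the counters modulo a number larger than twice their final magnitude makes the space independent of the length of the stream. We count the space for the seed, the counters and the final computation. We do not optimize the running time.

\paragraph{Normalization.}
Until Section~\ref{sec:high} we work in the setting of Theorem~\ref{thm:moderate}. We may assume $\eps\ge1/\log_2n$, since $n^\eps\le2$ below this value. Multiply all coordinates by $30nk$. The points are then integer points of
\[
\Omega=[0,2^L]^k,\qquad L=\lceil\log_2(30nk\Delta)\rceil,
\]
and either $\sigma=0$ or $\nm\sigma\ge30nk$. The case $\sigma=0$ will be detected directly, so assume $\sigma\neq0$.

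\subsection{A Smooth Hierarchical Decomposition}

Let $\beta$ be the quadratic B-spline:
\[
\beta(t)=\begin{cases}\frac34-t^2&|t|\le\frac12,\\[2pt] \frac12(\frac32-|t|)^2&\frac12\le|t|\le\frac32,\\[2pt] 0&|t|\ge\frac32.\end{cases}
\]
It is continuously differentiable, its integer translates sum to $1$, and it satisfies the standard refinement identity
\begin{equation}\label{eq:refine}
\beta(t/2)=\tfrac14\beta(t+\tfrac32)+\tfrac34\beta(t+\tfrac12)+\tfrac34\beta(t-\tfrac12)+\tfrac14\beta(t-\tfrac32).
\end{equation}

For $0\le i\le L$, the set $V_i$ of \emph{nodes of level $i$} consists of the points of $2^i(\Z+\frac12)^k$ at $\ell_\infty$ distance less than $\frac32 2^i$ from $\Omega$. These sets are disjoint, and we put $V=V_0\cup\dots\cup V_L$. The origin $o$ is the \emph{root}, and is the only node of level $L+1$. For $x\in\Omega$ define
\[
\psi_v(x)=\prod_{l=1}^k\beta\Big(\frac{x_l-v_l}{2^i}\Big)\quad(v\in V_i),\qquad\qquad\psi_o(x)=1 .
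\]

We define a random walk that climbs one level per step. From $v\in V_i$ with $i<L$, each coordinate independently moves to a point of $2^{i+1}(\Z+\frac12)$. It goes to the one at distance $\frac122^i$ with probability $\frac34$, and to the one at distance $\frac322^i$ with probability $\frac14$. The result lies in $V_{i+1}$. From $V_L$ the walk moves to $o$. If a step from $v$ to $w$ is possible, then $v$ is a \emph{child} of $w$ and $w$ is a \emph{parent} of $v$.

The \emph{walk from a point} $x\in\Omega$ is the sequence $X_0,\dots,X_{L+1}$, where $X_0=v\in V_0$ with probability $\psi_v(x)$. We write $\E_x$ and $\E_v$ for expectations over the walk from a point $x$ and from a node $v$. In the latter case, $v^+$ denotes the node after $v$.

\begin{lemma}\label{lem:walk}
For $x,x'\in\Omega$ and every level $i$, the following hold.
\begin{enumerate}
\item[(a)] $\Pr_x[X_i=v]=\psi_v(x)$ for each node $v$ of level $i$. So $X_i$ takes at most $3^k$ values, and $\|X_i-x\|_\infty\le\frac322^i$.
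\item[(b)] $\sum_v|\psi_v(x)-\psi_v(x')|\le3\cdot2^{-i}\|x-x'\|_2$, where $v$ ranges over level $i$.
\item[(c)] A step from level $i$ has Euclidean length at most $3\sqrt k\,2^i$. Every node has at most $2^k$ parents and at most $4^k$ children.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by induction on $i$, applying~\eqref{eq:refine} in each coordinate. For (c), each coordinate changes by at most $\frac322^i$, or by at most $\frac522^L$ on the last step. The counts follow from the definition of the walk and from $|V_L|=3^k$.

Part (b) is trivial for the root, so let $i\le L$. Draw $v$ with probability $\psi_v(x)$, and let $S_l$ be the logarithmic derivative in $x_l$ of the $l$-th factor of $\psi_v(x)$. The $S_l$ are independent. They have mean zero, because the translates of $\beta$ sum to $1$ and $\beta'$ vanishes wherever $\beta$ does. The three weights in coordinate $l$ are $\frac12(\frac12-s)^2$, $\frac34-s^2$ and $\frac12(\frac12+s)^2$ for some $|s|\le\frac12$. Hence
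\[
4^i\,\E S_l^2\le2+\frac{4s^2}{3/4-s^2}+2\le6 .
\]
For a unit vector $e$ we get $\sum_v|\partial_e\psi_v(x)|=\E|\sum_le_lS_l|\le\sqrt6\cdot2^{-i}$. Now integrate along the segment from $x$ to $x'$.
\end{proof}

\subsection{The Discrepancy Vector}

Define $y\in\R^V$ by
\[
y_v=2^i\langle\sigma,\psi_v\rangle\quad(v\in V_i),\qquad\qquad Y=\|y\|_1 .
\]
The vector $y$ is a linear function of $\sigma$. It has at most $2n3^k(L+1)$ nonzero entries, and each is an integer multiple of $2^{-k(2L+3)}$. Let $\sigma_0=\sum_x\sigma(x)\E_x[\delta_{X_0}]$. The next lemma is the analogue of the usual quadtree bound.

\begin{lemma}\label{lem:coarse}
We have $\nm{\sigma_0}\ge0.9\nm\sigma$ and $1\le Y\le3(L+1)\nm\sigma\le2^{3L-2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:walk}(a), $\nm{\sigma-\sigma_0}\le2n\cdot\frac32\sqrt k\le\nm\sigma/10$, which gives the first claim. Telescoping $\delta_{X_0}-\delta_o$ along the walk, and using that $\sigma$ has total mass zero, we get
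\[
\sigma_0=\sum_{i=0}^L\sum_{v\in V_i}2^{-i}y_v\,\E_v[\delta_v-\delta_{v^+}].
\]
So $3\sqrt k\,Y\ge\nm{\sigma_0}\ge27nk$, and $Y\ge1$. By Lemma~\ref{lem:walk}(b), the function $2^i\sum_{v\in V_i}\operatorname{sign}(y_v)\psi_v$ is $3$-Lipschitz on $\Omega$. Pairing it with $\sigma$ gives $\sum_{v\in V_i}|y_v|\le3\nm\sigma$, and we sum over $i$. Finally, $\nm\sigma\le n\sqrt k\,2^L\le2^{2L}/30$ and $L+1\le2^L$.
\end{proof}

\section{An Estimator for EMD Built from Local Pieces}\label{sec:estimator}

\subsection{Setup: Neighborhoods, Landmarks and Classes}

The \emph{neighborhood} of a node $v\in V_i$ is
\[
N(v)=\{u\in V_0\cup\dots\cup V_i:\ \|u-v\|_\infty\le5\cdot2^i\},
\]
and $N(o)=V$. Put $M=11^k(L+2)$. Note that $v\in N(v)$ for $v\in V$.

\begin{fact}\label{fact:nbhd}
(a) If $v$ has level $i$, $w$ has level $i+1$ and $\|v-w\|_\infty\le5\cdot2^i$, then $N(v)\subseteq N(w)$. In particular, neighborhoods increase along every walk. (b) Each $u\in V$ lies in at most $M$ neighborhoods.
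\end{fact}

\begin{proof}
Part (a) is the triangle inequality. For (b), each level has at most $11^k$ nodes whose neighborhood contains $u$.
\end{proof}

Let $\Gamma$ be the least power of two that is at least $10^4Mn^\eps$, and let $J=\lceil1/\eps\rceil+4$. We will often use that $J$, $k8^k$ and $3^k(L+1)$ are at most $M$. Suppose for now that we know a power of two $\hY$ with $Y\le\hY\le4Y$. By Lemma~\ref{lem:coarse},
\begin{equation}\label{eq:small}
\hY/\Gamma\le\nm\sigma/1000 ,
\end{equation}
so additive errors of this size are harmless. Define the thresholds
\[
\theta_j=\hY\,\Gamma^{j-J},\qquad j=1,\dots,J .
\]
Let $Q=2^{k(2L+3)}\hY\Gamma^{13}$, and let $(\xi_u)_{u\in V}$ be pairwise independent and uniform on $\{1/Q,2/Q,\dots,1\}$.

\begin{definition}
For $1\le j<J$, the set of \emph{$j$-landmarks} is $\Lambda_j=\{u\in V:|y_u|/\xi_u\ge\theta_j\}$. We also set $\Lambda_0=V$ and $\Lambda_J=\emptyset$. The \emph{class} $c(v)$ of a node $v\in V$ is the largest $j$ such that $N(v)\cap\Lambda_j\ne\emptyset$. The root has class $J$.
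\end{definition}

Since $Q|y_u|/\theta_j$ is an integer, for $1\le j<J$ we have exactly
\begin{equation}\label{eq:landmark}
\Pr[u\in\Lambda_j]=\min\{1,|y_u|/\theta_j\}.
\end{equation}
By Fact~\ref{fact:nbhd}(a), the class never decreases along a walk.

\subsection{The Estimator}

Let $T_j$ be the first node of class at least $j$ on the walk. Thus $T_0=X_0$ and $T_J=o$. For $0\le j<J$ and a node $w$, define the \emph{piece}
\[
\pi_{j,w}=\sum_x\sigma(x)\,\E_x\big[(\delta_{T_j}-\delta_w)\,\ind\{T_{j+1}=w\}\big].
\]
This is a signed measure of total mass zero. It describes the demand that is carried from class $j$ into the top node $w$. Our estimator routes every piece optimally, and ignores class $0$:
\[
Z=\sum_{j=1}^{J-1}\sum_w\nm{\pi_{j,w}} .
\]
We prove the next two lemmas in Sections~\ref{sec:upper} and~\ref{sec:lower}. Both hold for every outcome of $\xi$.

\begin{lemma}\label{lem:upper}
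For every $1\le j<J$, we have $\sum_w\nm{\pi_{j,w}}\le20\sqrt k\,\nm\sigma$.
\end{lemma}

\begin{lemma}\label{lem:lower}
We have $Z\ge0.9\nm\sigma-\hY/\Gamma$.
\end{lemma}

Together with~\eqref{eq:small}, they give the main result of this section.

\begin{theorem}\label{thm:estimator}
For every outcome of $\xi$, we have $0.899\,\nm\sigma\le Z\le20(J-1)\sqrt k\,\nm\sigma$.
\end{theorem}

\subsection{A Structural Lemma: Upper Bounding the Estimator}\label{sec:upper}

Fix $x_0\in\Omega$. Call a node of level $i$ \emph{near} $x_0$ if its $\ell_\infty$ distance from $x_0$ is at most $\frac532^i$. The root is always near $x_0$. For $1\le l\le J$, let $I_l$ be the least level that contains a node near $x_0$ of class at least $l$. Clearly $I_l\le I_{l+1}$.

\begin{lemma}\label{lem:twolevels}
Let $x\in\Omega$ satisfy $\|x-x_0\|_2\le\frac16$. On every possible walk from $x$, the node $T_l$ has level $I_l$ or $I_l+1$, and $\|T_l-x_0\|_2\le\frac{10}3\sqrt k\,2^{I_l}$.
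\end{lemma}

\begin{proof}
Every node of the walk is near $x_0$, since $\frac322^i+\frac16\le\frac532^i$. So $T_l$ has level at least $I_l$. If $I_l=L+1$, then $T_l=o$. Otherwise, let $v$ be a node of level $I_l$ that is near $x_0$ and has class at least $l$. Then
\[
\|v-X_{I_l+1}\|_\infty\le\tfrac532^{I_l}+\tfrac532^{I_l+1}=5\cdot2^{I_l}.
\]
By Fact~\ref{fact:nbhd}(a), the node $X_{I_l+1}$ has class at least $l$. The distance bound follows because $T_l$ is near $x_0$ and has level at most $I_l+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
For each $w$, choose a $1$-Lipschitz function $f_w:\R^k\to\R$ with $f_w(w)=0$ and $\langle\pi_{j,w},f_w\rangle=\nm{\pi_{j,w}}$. Define
\[
F(x)=\E_x\big[f_{T_{j+1}}(T_j)\big]\qquad(x\in\Omega).
\]
Then $\sum_w\nm{\pi_{j,w}}=\langle\sigma,F\rangle$, so it is enough to show that $F$ is $20\sqrt k$-Lipschitz on $\Omega$. As $\Omega$ is convex, we need only compare points $x,x_0\in\Omega$ with $\|x-x_0\|_2\le\frac16$.

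We use the following observation. Let $G$ be a function of $(X_I,\dots,X_{L+1})$ with $|G|\le C$ on all possible walks from $x$ and from $x_0$. By the Markov property, the conditional expectation of $G$ given $X_I=v$ does not depend on the starting point. Lemma~\ref{lem:walk}(a,b) therefore gives
\begin{equation}\label{eq:tv}
|\E_xG-\E_{x_0}G|\le3C\,2^{-I}\|x-x_0\|_2 .
\end{equation}

Now split the integrand as $f_{T_{j+1}}(T_j)=G_1+G_2$, where
\[
G_1=f_{T_{j+1}}(x_0),\qquad G_2=f_{T_{j+1}}(T_j)-f_{T_{j+1}}(x_0).
\]
We apply Lemma~\ref{lem:twolevels} to the walks from both $x$ and $x_0$. The term $G_1$ is determined by the walk from level $I_{j+1}$ onward, and
\[
|G_1|\le\|x_0-T_{j+1}\|_2\le\tfrac{10}3\sqrt k\,2^{I_{j+1}}.
\]
The term $G_2$ is determined by the walk from level $I_j$ onward, because $I_j\le I_{j+1}$, and
\[
|G_2|\le\|T_j-x_0\|_2\le\tfrac{10}3\sqrt k\,2^{I_j}.
\]
By~\eqref{eq:tv}, each term contributes at most $10\sqrt k\,\|x-x_0\|_2$ to $|F(x)-F(x_0)|$.
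\end{proof}

\subsection{Lower Bounding the Estimator}\label{sec:lower}

We first express the pieces in terms of $y$. Let $v\in V_i$ have class $j$. With respect to the walk from $v$, define
\[
q_{v,w}=\Pr\nolimits_v[T_{j+1}=w],\qquad\mu_{v,w}=2^{-i}\,\E_v\big[(\delta_v-\delta_{v^+})\,\ind\{T_{j+1}=w\}\big].
\]
By Lemma~\ref{lem:walk}(c),
\begin{equation}\label{eq:mu}
\nm{\mu_{v,w}}\le3\sqrt k\,q_{v,w},\qquad\sum_wq_{v,w}=1 .
\end{equation}

\begin{lemma}\label{lem:local}
For $0\le j<J$ and every node $w$,
\[
\pi_{j,w}=\sum_{v:\ c(v)=j}y_v\,\mu_{v,w}.
\]
Only nodes $v$ with $N(v)\subseteq N(w)$ have $q_{v,w}>0$. The class-$j$ nodes with $q_{v,w}>0$, and their measures $\mu_{v,w}$, are determined by $\Lambda_j\cap N(w)$ and $\Lambda_{j+1}\cap N(w)$.
\end{lemma}

\begin{proof}
Classes do not decrease along the walk, so
\[
\delta_{T_j}-\delta_{T_{j+1}}=\sum_{i:\ c(X_i)=j}(\delta_{X_i}-\delta_{X_{i+1}}).
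\]
Given $X_i=v$ with $c(v)=j$, the node $T_{j+1}$ comes after $v$. The formula now follows from the Markov property and the identity $\sum_x\sigma(x)\Pr_x[X_i=v]=2^{-i}y_v$.

Every node from which $w$ can be reached has its neighborhood inside $N(w)$. For each such node, and for $w$ itself, the two landmark sets in the statement thus determine whether its class is less than, equal to, or greater than $j$. This is all that $q_{v,w}$ and $\mu_{v,w}$ depend on.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
The pieces telescope to $\sum_{j=0}^{J-1}\sum_w\pi_{j,w}=\sigma_0$. The triangle inequality and Lemma~\ref{lem:coarse} give
\[
Z\ge0.9\nm\sigma-\sum_w\nm{\pi_{0,w}}.
\]
A node $v$ of class $0$ is not a $1$-landmark, so $|y_v|<\theta_1$. At most $2nM$ entries of $y$ are nonzero. By Lemma~\ref{lem:local} and~\eqref{eq:mu},
\[
\sum_w\nm{\pi_{0,w}}\le3\sqrt k\cdot2nM\cdot\hY\Gamma^{1-J}\le\hY/\Gamma .
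\]
The last step uses $J-1=\lceil1/\eps\rceil+3$, $\Gamma^{\lceil1/\eps\rceil}\ge n$ and $6\sqrt kM\le\Gamma^2$.
\end{proof}

\subsection{Variance of the Sampled Estimator}

For $1\le j<J$, let $W_j\subseteq V\cup\{o\}$ contain each node with probability
\[
r_j=\min\{1,\ \Gamma^6\theta_j/\hY\},
\]
pairwise independently. The sets $W_j$ are independent of each other and of $\xi$. Put
\[
\widetilde Z=\sum_{j=1}^{J-1}\frac1{r_j}\sum_{w\in W_j}\nm{\pi_{j,w}} .
\]

\begin{lemma}\label{lem:variance}
With probability at least $0.999$ over $\xi$ and the sets $W_j$, we have $|\widetilde Z-Z|\le\hY/\Gamma$.
\end{lemma}

\begin{proof}
Given $\xi$, the variable $\widetilde Z$ has mean $Z$ and variance at most $\sum_{j:r_j<1}r_j^{-1}\sum_w\nm{\pi_{j,w}}^2$. Fix $j$ with $r_j<1$. Then $j+1<J$ and $r_j=\Gamma^5\theta_{j+1}/\hY$. For $u\in V$, let $m(u)=\sum_{v\in N(u)}|y_v|$.

If $c(v)=j$ and $q_{v,w}>0$, then some walk from $v$ enters $w$ from a child $u$ of class $j$, and $v\in N(u)$. Lemma~\ref{lem:local} and~\eqref{eq:mu} thus give
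\[
\nm{\pi_{j,w}}\le3\sqrt k\sum_{u\text{ child of }w}m(u)\,\ind\{c(u)\le j\}.
\]
By Cauchy--Schwarz and the counts in Lemma~\ref{lem:walk}(c),
\[
\sum_w\nm{\pi_{j,w}}^2\le9k8^k\sum_{u\in V}m(u)^2\,\ind\{c(u)\le j\}.
\]

The event $c(u)\le j$ says that $N(u)$ has no $(j+1)$-landmark. It is impossible if some $v\in N(u)$ has $|y_v|\ge\theta_{j+1}$. Otherwise, by~\eqref{eq:landmark}, the number of such landmarks has mean $m(u)/\theta_{j+1}$, and its variance is at most its mean. In both cases, Chebyshev's inequality yields $m(u)\Pr[c(u)\le j]\le\theta_{j+1}$. Also $\sum_um(u)\le MY$ by Fact~\ref{fact:nbhd}(b). Hence
\[
\E\sum_w\nm{\pi_{j,w}}^2\le9M^2\,\hY\theta_{j+1}.
\]
Summing over $j$, we get $\E(\widetilde Z-Z)^2\le9M^3\hY^2/\Gamma^5$. By Markov's inequality, the lemma fails with probability at most $9M^3/\Gamma^3<0.001$.
\end{proof}

\section{A One-Pass Linear Sketch in Moderate Dimensions}\label{sec:sketch}

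\subsection{Preliminaries: Sketching Tools}

We use two standard linear sketches for a vector $z\in\Z^D$.

\begin{fact}[$\ell_1$ estimation~\cite{Ind06,KNW10}]\label{fact:l1}
If $\|z\|_1\le U$, there is a linear sketch of $\polylog(DU)$ bits, including its seed, that returns a value in $[0.9\|z\|_1,1.1\|z\|_1]$ with probability at least $0.99$.
\end{fact}

\begin{fact}[Point queries~\cite{CM05}]\label{fact:point}
For $t\ge1$ and $\eta\in(0,\frac12)$, there is a linear sketch with $O(t\log(D/\eta))$ counters, each a sum of coordinates of $z$, and with a seed of $\polylog(Dt/\eta)$ bits. From it, any coordinate of a vector $\hat z$ can be computed on demand, and $\|\hat z-z\|_\infty\le\|z\|_1/t$ with probability at least $1-\eta$.
\end{fact}

Both facts apply to vectors with a known common denominator. For us $D=|V|=2^{O(kL)}$.

\subsection{The Algorithm}

Let $U_j=\bigcup_{w\in W_j}N(w)$, and define $z^j\in\R^V$ by
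\[
z^j_u=\frac{y_u}{\xi_u}\,\ind\{u\in U_j\}.
\]
Once $\xi$ and $W_j$ are fixed, this is a linear function of $\sigma$. To obtain a common denominator, let $\bar z^j$ be the same vector with each $1/\xi_u$ rounded to a multiple of $\Gamma^{-J-14}$. Then
\begin{equation}\label{eq:round}
\|\bar z^j-z^j\|_1\le Y\Gamma^{-J-14}\le\theta_j\Gamma^{-14}.
\end{equation}

\begin{framed}
\noindent\textbf{Algorithm 1: the sketch for a given value $\hY$.}
\begin{enumerate}
\item Before the stream, draw the hash functions that define $\xi$ and $W_1,\dots,W_{J-1}$.
\item During the stream, for each $1\le j<J$, maintain the sketch of Fact~\ref{fact:point} on $\bar z^j$, with $t=\Gamma^{23}$ and $\eta=1/(1000J)$. Let $\hat z^j$ be the resulting estimate.
\item After the stream, for each $1\le j<J$:
\begin{enumerate}
\item For $l\in\{j,j+1\}$ with $l<J$, declare $u\in U_j$ an $l$-landmark if $|\hat z^j_u|\ge\theta_l$. Abort if more than $\Gamma^9$ nodes are declared.
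\item For $w\in W_j$, form $\hat\pi_{j,w}$ by the formula of Lemma~\ref{lem:local}, using the declared landmarks and using $\xi_v\hat z^j_v$ in place of $y_v$.
\end{enumerate}
\item Output $\widehat Z=\sum_{j=1}^{J-1}r_j^{-1}\sum_{w\in W_j}\nm{\hat\pi_{j,w}}$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:recover}
If $Y\le\hY\le4Y$, then with probability at least $0.998$ Algorithm~1 does not abort and $|\widehat Z-\widetilde Z|\le\hY/\Gamma$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:moderate} Given Lemma~\ref{lem:recover}}

Run an independent copy of Algorithm~1 for each $\hY\in\{1,2,4,\dots,2^{3L}\}$,  and run the sketch of Fact~\ref{fact:l1} on $y$. If the latter returns $0$, output $0$. This handles the case $\sigma=0$. Otherwise, round its estimate divided by $0.9$ up to a power of two. With probability $0.99$ this gives a value $\hY\in[Y,4Y]$, which is in our list by Lemma~\ref{lem:coarse}. We decode only that copy.

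By Lemmas~\ref{lem:variance} and~\ref{lem:recover}, with overall probability at least $0.98$ we have $|\widehat Z-Z|\le2\hY/\Gamma$. Theorem~\ref{thm:estimator} and~\eqref{eq:small} then give
\[
0.89\,\nm\sigma\le\widehat Z\le20J\sqrt k\,\nm\sigma .
\]
We compute $\widehat Z$ to within one percent, double it, and undo the rescaling of the coordinates. Since $J=O(1/\eps)$, this is the claimed approximation.

It remains to bound the space. The numbers $Q$ and $1/r_j$ are powers of two, so the pairwise independent variables need seeds of $O(kL+J\log\Gamma)$ bits. This also bounds the length of a counter, and there are $\Gamma^{O(1)}$ counters in all. An update changes at most $M$ entries of $y$. For each of them, membership in $U_j$ is tested by enumerating at most $M$ nodes.

In Step 3 we scan $V$ and store only the declared landmarks. At most $M\Gamma^9$ nodes have one of them in their neighborhood. These include every $w$ with $\hat\pi_{j,w}\ne0$ and every $v$ that contributes to such a piece. The measures $\mu_{v,w}$ are computed by dynamic programming over these nodes and their parents. Each norm in Step 4 is then a transportation problem of size $\Gamma^{O(1)}$. The total space is $\Gamma^{O(1)}=(2^kn^\eps\log(n\Delta))^{O(1)}$. \qed

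\subsection{Proof of Lemma~\ref{lem:recover}}

By Fact~\ref{fact:nbhd}(b), $\Pr[u\in U_j]\le Mr_j$. Therefore
\begin{equation}\label{eq:sampled}
\E\sum_{u\in U_j}|y_u|\le Mr_jY\le M\Gamma^6\theta_j .
\end{equation}
We show that three events hold for all $j$ simultaneously, except with probability $0.002$.

\paragraph{The sampled vector is small.}
We have $\E[1/\xi_u]\le1+\ln Q$. Moreover $\ln Q\le k(2L+3)+3L+13\ln\Gamma\le M+13\ln\Gamma$, so $\E[1/\xi_u]\le\Gamma$. Since $\xi$ is independent of $W_j$, inequality~\eqref{eq:sampled} gives $\E\|z^j\|_1\le M\Gamma^7\theta_j$. By Markov's inequality, except with probability $JM/\Gamma^2\le10^{-8}$, for all $j$,
\begin{equation}\label{eq:ev1}
\|z^j\|_1\le\Gamma^9\theta_j .
\end{equation}

\paragraph{No sampled coordinate is close to a threshold.}
Put $\tau=\Gamma^{-13}$. Call $u\in U_j$ \emph{ambiguous} if $\big||z^j_u|-\theta_l\big|\le\tau\theta_l$ for some $l\in\{j,j+1\}$. This is impossible if $y_u=0$. Otherwise, for a fixed $l$, it confines $\xi_u$ to an interval of length at most $3\tau|y_u|/\theta_l$. Our choice of $Q$ ensures $1/Q\le\tau|y_u|/\theta_l$, so this interval has probability at most $4\tau|y_u|/\theta_l$. By~\eqref{eq:sampled}, the expected number of ambiguous nodes over all $j$ is at most $8\tau JM\Gamma^6\le10^{-8}$. So there are none, except with that probability.

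\paragraph{The point queries succeed.}
Except with probability $0.001$, all $J-1$ sketches meet the guarantee of Fact~\ref{fact:point}. With~\eqref{eq:round} and~\eqref{eq:ev1}, this gives
\begin{equation}\label{eq:ev3}
\|\hat z^j-z^j\|_\infty\le\frac{(\Gamma^9+1)\theta_j}{\Gamma^{23}}+\frac{\theta_j}{\Gamma^{14}}\le\tau\theta_j .
\end{equation}

\paragraph{Decoding.}
Assume all three events. No node is ambiguous, so by~\eqref{eq:ev3} Step 3(a) finds exactly the sets $\Lambda_j\cap U_j$ and $\Lambda_{j+1}\cap U_j$. By~\eqref{eq:ev1} we have $|\Lambda_j\cap U_j|\le\Gamma^9$, so the algorithm does not abort. By Lemma~\ref{lem:local}, Step 3(b) uses the correct nodes $v$ and the correct measures $\mu_{v,w}$ for every $w\in W_j$.

Let $C_j$ be the set of nodes $v$ of class $j$ with $q_{v,w}>0$ for some $w\in W_j$. Every $v\in C_j$ has $N(v)\subseteq U_j$, and $N(v)$ contains a $j$-landmark. Hence $|C_j|\le M\Gamma^9$ by Fact~\ref{fact:nbhd}(b). Also $v\in U_j$ and $\xi_v\le1$, so $|\xi_v\hat z^j_v-y_v|\le\tau\theta_j$. By~\eqref{eq:mu},
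\[
\sum_{w\in W_j}\nm{\hat\pi_{j,w}-\pi_{j,w}}\le3\sqrt k\,|C_j|\,\tau\theta_j\le3\sqrt k\,M\,\Gamma^{-4}\theta_j .
\]
Finally, $r_j\ge\theta_j/\hY$. Dividing by $r_j$ and summing over $j$ gives
\[
|\widehat Z-\widetilde Z|\le3M^3\Gamma^{-4}\hY\le\hY/\Gamma .\qquad\qed
\]

\section{From Moderate to High Dimensions}\label{sec:high}

We project to fewer dimensions than the Johnson--Lindenstrauss lemma requires. It is well known that a Gaussian projection to $k$ dimensions contracts no pair by more than $O(n^{2/k})$~\cite{Mat90}. For EMD, expansion matters only on average over an optimal matching. Stable random variables, used as in~\cite{Ind06}, extend this to $\ell_p$.

Let $S$ have characteristic function $e^{-|t|^p}$, where $1<p\le2$. We use three standard properties of $S$~\cite{Nol20}. First, a linear combination $\sum_lu_lS_l$ of independent copies is distributed as $\|u\|_pS$. Second, the density of $S$ is at most $\frac1\pi\int_0^\infty e^{-t^p}dt\le\frac1\pi$. Third, $\Pr[|S|>t]=O_p(t^{-p})$.

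\begin{lemma}\label{lem:project}
Let $k\ge1$ and $s=\frac12(100n^2)^{-1/k}$. There are a number $\lambda>0$ and a random $k\times d$ integer matrix $H$ such that, for any $A,B\subset\R^d$ with $|A|=|B|\le n$, the following hold with probability at least $0.97$. The entries of $H$ are at most $O_p((ndk)^3)$ in absolute value, and
\[
\tfrac12\lambda s\sqrt k\cdot\EMD_p(A,B)\ \le\ \EMD(HA,HB)\ \le\ O_p(\lambda k^{1/p})\cdot\EMD_p(A,B).
\]
\end{lemma}

\begin{proof}
Let $G$ be a $k\times d$ matrix of independent copies of $S$. If $\|u\|_p=1$, then $Gu$ consists of $k$ independent copies of $S$.

A Euclidean ball of radius $s\sqrt k$ has volume at most $(\sqrt{2\pi e}\,s)^k$. By the density bound,
\[
\Pr\big[\|Gu\|_2\le s\sqrt k\big]\le(2s)^k=\frac1{100n^2}.
\]
So with probability $0.99$, we have $\|G(a-b)\|_2\ge s\sqrt k\,\|a-b\|_p$ for all $a\in A$ and $b\in B$.

Next we show $\E\|Gu\|_2=O_p(k^{1/p})$. For $p=2$ this follows from $\E S^2=2$. For $p<2$, split the coordinates at magnitude $h=k^{1/p}$. The tail bound gives
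\[
\E\|Gu\|_2\le\big(k\,\E[S^2\ind\{|S|\le h\}]\big)^{1/2}+k\,\E[|S|\ind\{|S|>h\}]
=O_p\big((kh^{2-p})^{1/2}+kh^{1-p}\big)=O_p(k^{1/p}).
\]
By Markov's inequality, with probability $0.99$ the image under $G$ of a fixed optimal matching costs $O_p(k^{1/p})\cdot\EMD_p(A,B)$. Since $\E|S|=O_p(1)$, with probability $0.99$ all entries of $G$ are $O_p(kd)$ in absolute value.

Let $\lambda=\sqrt d/s\le200n^2\sqrt d$, and obtain $H$ by rounding each entry of $\lambda G$ to the nearest integer. For every $x\in\R^d$,
\[
\|(H-\lambda G)x\|_2\le\tfrac12\sqrt{kd}\,\|x\|_2\le\tfrac12\lambda s\sqrt k\,\|x\|_p .
\]
Combining this with the three events above proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps'=\eps/C$ for a large absolute constant $C$, and let $k=\lceil\eps'\log_2n\rceil$. Draw $H$ from Lemma~\ref{lem:project}, and abort if its entries are too large. Storing $H$ takes $d\cdot\polylog(nd)$ bits. The map $x\mapsto Hx$, followed by a fixed translation, sends $[\Delta]^d$ into $[\Delta']^k$ with $\log\Delta'=O(\log(nd\Delta))$. The image of $\sigma$ under this map is a linear function of $\sigma$.

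Apply Theorem~\ref{thm:moderate} to the image, with parameter $\eps'$, and divide the result by $\frac12\lambda s\sqrt k$. The sketch takes $n^{O(\eps')}\polylog(nd\Delta)$ bits, which is within the claimed bound when $C$ is large. We have $1/s\le200\cdot2^{2/\eps'}$. So with probability at least $0.95$, the output is at least $\EMD_p(A,B)$, and exceeds it by a factor of at most
\[
O\Big(\frac{\sqrt k}{\eps'}\Big)\cdot O_p\Big(\frac{k^{1/p}}{s\sqrt k}\Big)\le2^{O(1/\eps)}(\log n)^{1/p}.
\]
The median of $O(\log n)$ independent copies succeeds with high probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mpc}]
Use Theorem~\ref{thm:main} with $p=2$ and $\eps=\gamma/2$. Broadcast the seed along a tree of machines with fan-out $n^{\gamma/2}$ and depth $O(1/\gamma)$. Each machine sketches its own points, the sketches are added along the same tree, and the machine at the top decodes the sum. No machine holds more than $O(n^{\gamma/2})$ sketches at a time, and we use only as many machines as are needed to store the input.
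\end{proof}

\end{document}
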